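\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,microtype,geometry,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\Z[\tfrac12]}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Htr}{\Ha_{\mathrm{tr}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

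\title{Semiring-homomorphic graph invariants below the Haemers bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Shannon capacity is the pointwise minimum of the semiring-homomorphic graph invariants, so the invariants that matter for it are the minimal ones. The Lov\'asz number is minimal. We prove that the fractional Haemers bound in characteristic zero is not. There is a graph of Shannon capacity $32$ whose tracial Haemers bound, and whose fractional Haemers bound in every odd characteristic, equal $32$, while its fractional Haemers bound in characteristic zero and its Lov\'asz number are larger. This settles the separation problem of Gao, Gribling and Li, and shows that the fractional Haemers bound violates the Lefschetz principle.

The underlying result is a negative answer to the rank-metric counterpart of Connes' embedding problem: there is a Sylvester rank function on a free complex algebra which is not a limit of rank functions of finite-dimensional representations. The proof combines operator scaling, a spectral gap and Galois conjugation.

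In contrast, no Haemers bound can be lowered on an odd cycle or its complement. We deduce that the perfect graphs are exactly those on whose induced subgraphs the Shannon capacity is multiplicative with every second factor.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We use the conventions of Fritz~\cite{fritz}, in which adjacent vertices are the distinguishable ones. With $\omega$ the clique number and $\ast$ the disjunctive product, the Shannon capacity is thus
\[
	\Theta(\bar G) = \sup_{n} \omega(G^{\ast n})^{1/n}.
\]
A nonnegative invariant $\eta$ of finite graphs with $\eta(K_1)=1$ is \textbf{semiring-homomorphic} if it is monotone under homomorphisms, additive under joins and multiplicative under disjunctive products. Zuiddam~\cite{zuiddam} proved that $\Theta(\bar G)=\min_\eta \eta(G)$, which makes the classification of these invariants a central problem of zero-error information theory.

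The examples treated in~\cite{fritz} are the fractional chromatic number, the projective rank, the Lov\'asz number $\vartheta(\bar G)$, and the fractional Haemers bound of $\bar G$ over a field $\F$~\cite{haemers,blasiak,BC}, which we denote by $\Ha_\F(G)$. Further examples have since been obtained by interpolation~\cite{vrana}, from R\'enyi divergences~\cite{MD}, and from the trace norm~\cite{li}.

An invariant which lies above another one can be dropped from Zuiddam's formula. This disposes of the fractional chromatic number and the projective rank, both of which dominate the Lov\'asz number. No other semiring-homomorphic invariant lies below the Lov\'asz number, because $\vartheta(\bar G)=\sup_H \omega(G\ast H)/\vartheta(\bar H)$~\cite{ADRSW}. For the Haemers bounds, minimality has been open. Gao, Gribling and Li~\cite{GGL} replaced matrices by elements of tracial von Neumann algebras and obtained a semiring-homomorphic invariant $\Htr\le\Ha_\C$, the \emph{tracial Haemers bound}. They left open whether it differs from $\Ha_\C$. Our main result is that it does.

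\begin{thm}
\label{main}
There is a finite graph $G$ such that
\[
	\omega(G)=\Theta(\bar G)=\Htr(G)=\Ha_\F(G)=32
\]
for every field $\F$ of odd characteristic, while $\vartheta(\bar G)>32$ and
\[
	\Ha_\F(G)\ge \Ha_\C(G)>32
\]
for every field $\F$ of characteristic zero.
\end{thm}

On the powers of $G$, the ratio $\Ha_\C/\Htr$ therefore grows like a positive power of the number of vertices.

The comparison between characteristics may be equally unexpected. For a fixed graph, the ordinary Haemers bound over $\C$ agrees with the one over $\bar\F_\ell$ for all large primes $\ell$, by the Lefschetz principle. After fractionalization, this fails even in the limit.

\begin{cor}
\label{limit}
The limit of $\Ha_{\F_\ell}$ along any nonprincipal ultrafilter on the primes is a semiring-homomorphic invariant $\eta$ with $\eta\le\Ha_\C$ and $\eta\ne\Ha_\C$.
\end{cor}

Behind Theorem~\ref{main} is a result of pure algebra. A \emph{Sylvester rank function} on a ring assigns a nonnegative real number to each matrix over it, subject to $\rk(0)=0$, $\rk(1)=1$ and
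\[
	\rk(ab)\le\min\{\rk(a),\rk(b)\},\qquad
	\rk\begin{pmatrix}a&c\\0&b\end{pmatrix}\ge\rk\begin{pmatrix}a&0\\0&b\end{pmatrix}=\rk(a)+\rk(b).
\]
A representation $\rho$ of finite dimension $d$ gives the example $\rank(\rho(\cdot))/d$. Whether these examples are dense for a free algebra is the counterpart of Connes' embedding problem in the rank metric; see~\cite{AP,elek,jaikin} for this circle of approximation questions. To our knowledge, the following is the first negative answer over any field.

\begin{thm}
\label{sylvester}
For every subfield $K\subseteq\C$, there is a Sylvester rank function on a finitely generated free $K$-algebra which is not in the pointwise closure of the rank functions of its finite-dimensional representations.
\end{thm}

It is stated in~\cite{GGL}, in analogy with~\cite{DP}, that Connes' embedding conjecture would imply $\Htr=\Ha_\C$. That conjecture is false~\cite{MIP}, but we make no use of this. Our von Neumann algebra is in fact a tracial ultraproduct of matrix algebras. So embeddability of the algebra at hand does not suffice to turn a tracial representation of a graph into finite-dimensional ones.

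Here is the idea of the proof. We use a group $\Gamma$ generated by three finite subgroups and containing a central element $z$ of infinite order. Suppose that complex matrices satisfy the relations of $\Gamma$ up to errors of small rank. No norm bounds are available, but we show that a change of basis makes the matrices nearly isometric on most of the space. Thus an eigenvalue of positive relative multiplicity has modulus one. Automorphisms of $\C$ preserve ranks, so all of its Galois conjugates have modulus one as well. In a von Neumann algebra, on the other hand, $z$ can be any scalar of modulus one, and we choose a conjugate of a Salem number. It then remains to express the situation through the adjacency relation of a graph.

Several ingredients are borrowed. The generating subgroups and the estimate on their angles are those of Ershov and Jaikin-Zapirain~\cite{EJ}, whose criterion for property~(T) builds on~\cite{DJ}. Playing a local spectral gap against an energy minimizer is familiar from fixed point theorems such as~\cite{IN}, and our energy is of Kempf--Ness type~\cite{KN}. Kazhdan groups with infinite centre have served as obstructions to other kinds of approximation in~\cite{thom,ISW}. The main new ingredient is a dimension-free inequality for three inner products (Lemma~\ref{triangle}). It involves only bounded operators, so that errors of small rank do no harm.

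Finally, we show that there are limits to how far a Haemers bound can be lowered. This has a consequence for the capacity itself, which was shown not to be multiplicative in general by Haemers~\cite{haemers}.

\begin{thm}
\label{perfect}
A finite graph is perfect if and only if each of its induced subgraphs $G$ satisfies $\Theta(\overline{G\ast H})=\Theta(\bar G)\,\Theta(\bar H)$ for all finite graphs $H$. In particular, this identity fails for the pentagon and a suitable $H$.
\end{thm}

\subsection*{Summary}

Section~\ref{sec_bounds} recalls the Haemers bounds and rank ultraproducts. In Section~\ref{sec_group}, we construct $\Gamma$ and a quotient $A$ of its group ring, and we represent $A$ in a von Neumann algebra and in odd characteristic. Section~\ref{sec_rigid} shows that $A$ has no approximate representations over $\C$, which gives Theorem~\ref{sylvester}. In Section~\ref{sec_graph}, we recover $A$ from a graph and prove Theorem~\ref{main} and Corollary~\ref{limit}. Section~\ref{sec_perfect} contains the proof of Theorem~\ref{perfect}, and Section~\ref{sec_open} lists what remains open.

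\section{Haemers bounds and rank ultraproducts}
\label{sec_bounds}

Rings and their homomorphisms are unital. Two idempotents $e,f$ are \emph{orthogonal} if $ef=fe=0$; no inner product is involved.

\begin{defn}
The \emph{fractional Haemers bound} $\Ha_\F(G)$ is the infimum of $d/r$ over all families of rank $r$ idempotents $e_v\in M_d(\F)$, indexed by $v\in V(G)$, such that $e_u$ and $e_v$ are orthogonal whenever $u\sim v$.
\end{defn}

Factoring $e_v=x_vy_v$, we may equivalently ask for $x_v\in\F^{d\times r}$ and $y_v\in\F^{r\times d}$ with
\begin{equation}
\label{factor}
	y_vx_v=1,\qquad y_ux_v=0\quad\text{for } u\sim v.
\end{equation}
This is the form used in~\cite{fritz}. The invariant $\Ha_\F$ is semiring-homomorphic~\cite{BC,fritz}. A solution of~\eqref{factor} is defined over a finitely generated subfield, which embeds into $\C$ if the characteristic is zero. Hence $\Ha_\F\ge\Ha_\C$ in that case.

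\begin{defn}[\cite{GGL}]
The \emph{tracial Haemers bound} $\Htr(G)$ is the infimum of all $c$ for which there are projections $P_v$ of trace $1/c$, in a von Neumann algebra with a faithful normal tracial state, such that $P_v\wedge\bigvee_{u\sim v}P_u=0$ for every $v\in V(G)$.
\end{defn}

By~\cite{GGL}, this invariant is semiring-homomorphic and satisfies $\Theta(\bar G)\le\Htr(G)\le\Ha_\C(G)$.

\begin{defn}
Fix positive integers $d_n$ and a nonprincipal ultrafilter on $\N$. For a sequence $a=(a_n)\in\prod_n M_{d_n}(\C)$, let $\rk(a)$ be the ultralimit of $\rank(a_n)/d_n$. The quotient $S$ of $\prod_n M_{d_n}(\C)$ by the ideal $\{a\mid\rk(a)=0\}$ is a \emph{complex rank ultraproduct}.
\end{defn}

The function $\rk$ descends to $S$. Since nullities are subadditive under products, $\rk(a)=\rk(b)=1$ implies $\rk(ab)=1$. Every field automorphism of $\C$, applied entrywise, induces a ring automorphism of $S$ which preserves $\rk$.

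\section{A group ring with a Salem relation}
\label{sec_group}

Fix a prime $p>1350^2$. Consider the discrete Heisenberg group, with generators $x,y$ and central commutator $\zeta=xyx^{-1}y^{-1}$. Let $R$ be its group algebra over $\F_p$, and let $L\subseteq R$ be the span of $1,x^{\pm1},y^{\pm1}$. We write $E_{ij}$ for matrix units and $e_{ij}(a)=1+aE_{ij}$ for elementary matrices.

\begin{defn}
The group $\Gamma\le\GL_3(R)$ is generated by the three subgroups
\[
	X_i:=\{\,e_{i,i+1}(a)\mid a\in L\,\},\qquad i\in\Z/3.
\]
We put $\Gamma_i:=\langle X_i,X_{i+1}\rangle$.
\end{defn}

The group $\Gamma_1$ consists of upper unitriangular matrices with entries in the finite-dimensional space $L^2$ spanned by the products of two elements of $L$. So it is finite. The same goes for $\Gamma_2$ and $\Gamma_3$, by a cyclic permutation of the indices.

\begin{lem}
The scalar matrix $z:=\diag(\zeta,\zeta,\zeta)$ belongs to the centre of $\Gamma$.
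\end{lem}

\begin{proof}
Only membership needs proof. The identity $[e_{ij}(a),e_{jk}(1)]=e_{ik}(a)$ shows that $\Gamma$ contains $e_{ij}(a)$ for all $i\ne j$ and $a\in L$. For $u\in\{x,y,-1\}$ it therefore contains $w_{ij}(u):=e_{ij}(u)e_{ji}(-u^{-1})e_{ij}(u)$. The commutator of
\[
	w_{12}(x)w_{12}(-1)=\diag(x,x^{-1},1)\quad\text{and}\quad w_{13}(y)w_{13}(-1)=\diag(y,1,y^{-1})
\]
is $\diag(\zeta,1,1)$. Permute the indices cyclically and multiply.
\end{proof}

The next estimate is from~\cite{EJ}; we include its short proof.

\begin{lem}
\label{angle}
In a finite-dimensional unitary representation of $\Gamma_i$, let $P$, $P'$ and $P_0$ be the averaging projections of $X_i$, $X_{i+1}$ and $\Gamma_i$. Then $\|PP'-P_0\|\le p^{-1/2}$.
\end{lem}

\begin{proof}
We may take $i=1$ and assume that the central subgroup $e_{13}(L^2)$ acts by a character $\chi$ of $L^2$. If $\chi$ is trivial, then the actions of $X_1$ and $X_2$ commute, and $PP'=P_0$.

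Otherwise $P_0=0$. The commutation relation gives $Pe_{23}(b)P=\chi(ab)Pe_{23}(b)P$ for $a,b\in L$. So this operator vanishes unless $\chi(ab)=1$ for all $a\in L$, and those $b$ form a proper subgroup of $L$. Averaging over $b$ gives $\|PP'\|^2=\|PP'P\|\le1/p$.
\end{proof}

Now consider the polynomial
\[
	f(t):=t^4-2t^3-2t+1.
\]
It is irreducible over $\Q$, by Eisenstein's criterion applied to $f(t+1)=t^4+2t^3-4t-2$. Its roots satisfy $t+t^{-1}=1\pm\sqrt3$. Two of them thus lie on the unit circle, and the other two do not.

\begin{defn}
The ring $A$ is the quotient of the group ring $\Zh[\Gamma]$ by the ideal generated by $f(z)$.
\end{defn}

\begin{prop}
\label{models}
\begin{enumerate}
\item For every odd prime $\ell$, there is a homomorphism $A\to M_d(\F_\ell)$ for some $d\ge1$.
\item There is a homomorphism $A\to\cM$, where $\cM$ is a tracial ultraproduct of complex matrix algebras.
\end{enumerate}
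\end{prop}

\begin{proof}
Reducing the Heisenberg group modulo $N$ maps $R$ onto a finite ring, and hence $\Gamma$ onto a finite group in which $z$ has order $N$. Let $\lambda$ be an $N$-th root of unity in some field. Inducing the character $z\mapsto\lambda$ from $\langle z\rangle$ to this finite group gives a nonzero finite-dimensional representation of $\Gamma$ in which $z$ acts as the scalar $\lambda$.

For (1), take a root $\lambda$ of $f$ in a finite extension of $\F_\ell$. It is nonzero and hence a root of unity. Restrict scalars to $\F_\ell$.

For (2), take complex roots of unity $\lambda_n$ converging to a root $\lambda$ of $f$. The corresponding induced representations are unitary. In their tracial ultraproduct, $z$ is the scalar $\lambda$.
\end{proof}

In particular, $\Zh$ is a subring of $A$.

\section{Approximate representations in the rank metric}
\label{sec_rigid}

Let $q_1,q_2,q_3$ be positive definite $d\times d$ matrices. We regard them as inner products on $\C^d$ and write $q_i(v)=v^*q_iv$. For $i\ne j$, put
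\[
	a_{ij}:=(q_i+q_j)^{-1}q_i,\qquad \xi_{ij}:=2a_{ij}-1.
\]
Then $a_{ij}+a_{ji}=1$ and $\xi_{ji}=-\xi_{ij}$. Diagonalizing $q_i$ and $q_j$ simultaneously shows that $a_{ij}$ is self-adjoint for both, with spectrum in $(0,1)$. An eigenvector $v$ of $\xi_{ij}$ with eigenvalue $s$ satisfies
\begin{equation}
\label{ratio}
	\frac{q_i(v)}{q_j(v)}=\frac{1+s}{1-s}.
\end{equation}
So $\xi_{ij}$ is a bounded measure of the discrepancy between the two inner products.

In this section, $\tr$ is the trace divided by $d$, and $\|b\|_2^2=\tr(b^*b)$, with the adjoint taken in the inner product under consideration. For a real polynomial $b$ in $a_{ij}$, we have $\|b\|_2^2=\tr(b^2)$ for both $q_i$ and $q_j$.

\begin{lem}
\label{triangle}
With indices in $\Z/3$,
\[
	\sum_i\|\xi_{i,i+1}\|_2^2\ \le\ 1350\sum_i\tr(\xi_{i,i-1}\,\xi_{i,i+1}).
\]
\end{lem}

\begin{proof}
Write $\sigma$ for the sum on the right. We work in the orthogonal direct sum $\bigoplus_i(\C^d,q_i)$. Let $\Pi$ be the orthogonal projection onto the $2d$-dimensional subspace $w_1+w_2+w_3=0$. Let $P_{ij}=P_{ji}\le\Pi$ project onto the $d$-dimensional subspace on which $w_i=-w_j$ and the remaining component vanishes.

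Minimizing $q_i(w_i-v)+q_j(w_j+v)$ over $v$ shows that the $(i,i)$ block of $P_{ij}$ is $a_{ij}$. For distinct $i,j,k$, the projections $P_{ij}$ and $P_{ik}$ have only the $i$-th summand in common. So the $(i,i)$ block of $P_{ij}P_{ik}$ is $a_{ij}a_{ik}$, and its other diagonal blocks vanish.

Put $T:=P_{12}+P_{13}+P_{23}-\frac32\Pi$ and $\tau:=\|T\|_2$. Expanding the square and using $\xi_{ji}=-\xi_{ij}$, we obtain
\begin{equation}
\label{tau}
	\tau^2=2\sum_i\tr(a_{i,i-1}\,a_{i,i+1})-\frac32=\frac\sigma2.
\end{equation}

Let $P,P',P''$ be the three projections $P_{ij}$ in any order, and put $B:=\frac32\Pi-P''$. Then $P+P'=B+T$, and therefore
\[
	PP'+P'P=(B+T)^2-(B+T)=\tfrac34\Pi-P''+BT+T(P+P'-1).
\]
Since $\|B\|\le\frac32$ and $\|P+P'-1\|\le1$, the last two terms together have $2$-norm at most $\frac52\tau$. Take the $(1,1)$ block for each of the three choices of $P''$, noting that $P_{23}$ annihilates the first summand. With $m$ the $(1,1)$ block of $\frac34\Pi$, we find that each of
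\[
	a_{12}a_{13}+a_{13}a_{12}-m,\qquad a_{12}-m,\qquad a_{13}-m
\]
has $2$-norm at most $\frac52\tau$. Hence $\|a_{12}-a_{13}\|_2\le5\tau$, and
\[
	\|a_{12}\xi_{12}\|_2=\|2a_{12}^2-a_{12}\|_2
	\le 2\|a_{12}-a_{13}\|_2+\|a_{12}a_{13}+a_{13}a_{12}-a_{12}\|_2\le15\tau .
\]
By symmetry, the same bound holds for every $a_{ij}\xi_{ij}$. Now $\xi_{ij}=a_{ij}\xi_{ij}-a_{ji}\xi_{ji}$, so that $\|\xi_{ij}\|_2\le30\tau$. The claim follows from~\eqref{tau}.
\end{proof}

\begin{thm}
\label{rigid}
Let $S$ be a complex rank ultraproduct and $\pi:\Gamma\to S^\times$ a group homomorphism. If $\gamma\in\Gamma$ and $\mu\in\C$ satisfy $\rk(\pi(\gamma)-\mu)<1$, then $|\mu|=1$.
\end{thm}

\begin{proof}
We suppress the index $n$ and write $d=d_n$. The notation $o(\cdot)$ refers to the ultrafilter.

We first lift the restrictions of $\pi$ to the finite groups $\Gamma_i$. Choose matrices $\psi(g)$ representing $\pi(g)$ for $g\in\Gamma_i$, with $\psi(1)=1$. The subspace
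\[
	\{\,v\mid\psi(g)\psi(h)v=\psi(gh)v\ \text{ for all } g,h\in\Gamma_i\,\}
\]
has codimension $o(d)$. It is invariant under $\psi$, since $\psi(g)\psi(h)\psi(k)v=\psi(ghk)v=\psi(gh)\psi(k)v$ for $v$ in it. Letting $\Gamma_i$ act trivially on a complement, we obtain a representation $\rho_i:\Gamma_i\to\GL_d(\C)$ which represents $\pi|_{\Gamma_i}$.

Next, we choose a $\rho_i$-invariant inner product $q_i$ for each $i$. Such triples form a complete Riemannian manifold, on which a tangent vector $(q_ib_i)_i$ has squared length $\sum_i\tr(b_i^2)$. Here $b_i$ is $q_i$-self-adjoint and commutes with $\rho_i$. Consider the nonnegative function
\[
	\Psi:=\frac1d\sum_{i<j}\log\frac{\det(q_i+q_j)^2}{\det q_i\,\det q_j}.
\]
Its derivative in the direction $(q_ib_i)_i$ is $\sum_i\tr\big((\xi_{i,i-1}+\xi_{i,i+1})b_i\big)$. So the gradient is bounded, and its descending flow exists for all time. As $\Psi\ge0$, the gradient becomes arbitrarily small along a flow line. Writing $\mathbb{E}_i$ for the average over conjugation by $\rho_i(\Gamma_i)$, we can thus arrange that
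\begin{equation}
\label{balanced}
	\|\mathbb{E}_i\xi_{i,i-1}+\mathbb{E}_i\xi_{i,i+1}\|_2=o(1)\qquad\text{for all } i.
\end{equation}

Let $g\in\Gamma_i\cap\Gamma_j$. Then $\rho_i(g)-\rho_j(g)$ has rank $o(d)$, so that $q_j':=\rho_i(g)^*q_j\rho_i(g)$ differs from $q_j$ by a matrix of rank $o(d)$. It follows that
\[
	\rho_i(g)^{-1}a_{ij}\,\rho_i(g)=(q_i+q_j')^{-1}q_i
\]
differs from $a_{ij}$ by a matrix of rank $o(d)$. Both are $q_i$-self-adjoint with spectrum in $(0,1)$, so their difference has $2$-norm $o(1)$.

Now let $\Gamma_i$ act on operators by conjugation through $\rho_i$. This action is unitary for the $2$-norm defined by $q_i$. We have just seen that $\xi_{i,i-1}$ is within $o(1)$ of its $X_i$-average, and that $\xi_{i,i+1}$ is within $o(1)$ of its $X_{i+1}$-average. Lemma~\ref{angle} gives
\[
	\tr(\xi_{i,i-1}\,\xi_{i,i+1})\le\tr(\mathbb{E}_i\xi_{i,i-1}\cdot\mathbb{E}_i\xi_{i,i+1})+p^{-1/2}\|\xi_{i,i-1}\|_2\|\xi_{i,i+1}\|_2+o(1).
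\]
By~\eqref{balanced}, the first term on the right is at most $o(1)$. Summing over $i$ and applying Lemma~\ref{triangle}, we find
\[
	\sum_i\|\xi_{i,i+1}\|_2^2\le\frac{1350}{\sqrt p}\sum_i\|\xi_{i,i+1}\|_2^2+o(1).
\]
By the choice of $p$, all $\|\xi_{ij}\|_2$ are $o(1)$.

Fix $\kappa>1$. By~\eqref{ratio}, there is now a subspace $W$ of codimension $o(d)$ on which $q_i\le\kappa q_j$ for all $i,j$. Write $\gamma=g_m\cdots g_1$ with $g_s\in\Gamma_{i_s}$, and put $h_0:=1$ and $h_s:=\rho_{i_s}(g_s)h_{s-1}$. Then $h_m$ represents $\pi(\gamma)$. The subspace $W':=\bigcap_{s=0}^m h_s^{-1}W$ has codimension $o(d)$. Each factor $\rho_{i_s}(g_s)$ preserves one of the three inner products, so
\[
	\kappa^{-2m}q_1(v)\le q_1(h_mv)\le\kappa^{2m}q_1(v)\qquad\text{for } v\in W'.
\]
By assumption, the kernel of $h_m-\mu$ has dimension at least a positive constant times $d$, so it contains a nonzero vector of $W'$. Hence $\kappa^{-m}\le|\mu|\le\kappa^m$. Let $\kappa\to1$.
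\end{proof}

\begin{cor}
\label{nohom}
There is no ring homomorphism from $A$ to a complex rank ultraproduct.
\end{cor}

\begin{proof}
Such a homomorphism $\pi$ satisfies $\prod_\mu(\pi(z)-\mu)=0$, where $\mu$ ranges over the roots of $f$. So $\rk(\pi(z)-\mu)<1$ for some root $\mu$. As $f$ is irreducible, an automorphism of $\C$ takes $\mu$ to a root off the unit circle. Composing $\pi$ with the induced automorphism of the ultraproduct contradicts Theorem~\ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sylvester}]
Take one free generator for each element of $X_1\cup X_2\cup X_3$. The free $\Zh$-algebra on these generators maps onto $A$, with countable kernel $I$. Proposition~\ref{models}(2) maps the free $K$-algebra to $\cM$. Pull back the von Neumann rank function of $\cM$, which assigns to a matrix the unnormalized trace of its range projection. The resulting Sylvester rank function vanishes on $I$.

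If it were in the stated closure, there would be a sequence of finite-dimensional representations along which the normalized rank of every element of $I$ tends to zero. After extending scalars to $\C$, these would define a homomorphism from $A$ to a complex rank ultraproduct, contrary to Corollary~\ref{nohom}.
\end{proof}

\section{Recovering the ring from a graph}
\label{sec_graph}

We call an idempotent in $M_{32}(A)$ \emph{split of rank $r$} if it is conjugate under $\GL_{32}(A)$ to $E_{11}+\dots+E_{rr}$. The number $r$ is unique by Proposition~\ref{models}(1).

\begin{defn}
The countable graph $\cG$ has the split idempotents of rank $1$ in $M_{32}(A)$ as vertices, with orthogonality as adjacency.
\end{defn}

This is an analogue over $A$ of the graphs which define the Haemers bound in~\cite{fritz}.

\begin{lem}
\label{upper}
Every finite subgraph $G$ of $\cG$ has $\Htr(G)\le32$, and $\Ha_\F(G)\le32$ for every field $\F$ of odd characteristic.
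\end{lem}

\begin{proof}
Apply the homomorphisms of Proposition~\ref{models} entrywise. In the first case, the vertices become idempotents of rank $d$ in $M_{32d}(\F_\ell)$. In the second case, they become idempotents $e_v\in M_{32}(\cM)$ similar to $E_{11}$, whose range projections have normalized trace $1/32$. The closed span of the ranges of the neighbours of $v$ lies in $\ker e_v$, and so it meets the range of $e_v$ trivially.
\end{proof}

\begin{prop}
\label{recover}
If $\Ha_\C(G)\le32$ for every finite subgraph $G$ of $\cG$, then there is a ring homomorphism from $A$ to a complex rank ultraproduct.
\end{prop}

We assume the hypothesis and prepare the proof with two lemmas.

\begin{lem}
\label{phi}
There are a complex rank ultraproduct $S$ and a map $\phi$ from the split idempotents of $M_{32}(A)$ to the idempotents of $S$ which preserves orthogonality, and such that $\sum_i\phi(e_i)=1$ whenever the $e_i$ are pairwise orthogonal with sum $1$.
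\end{lem}

\begin{proof}
Exhaust $\cG$ by finite induced subgraphs $G_n$, and represent $G_n$ by complex idempotents with $d/r\le32+1/n$. In the ultraproduct, this defines $\phi(e)$ for split $e$ of rank $1$, with $\rk(\phi(e))\ge1/32$.

For split $e$ of rank $r$, fix a decomposition into $r$ pairwise orthogonal split idempotents of rank $1$, and let $\phi(e)$ be the sum of their images. If $e$ and $e'$ are orthogonal, then so are their summands. Hence $\phi$ preserves orthogonality. If $\sum_ie_i=1$, then the ranks of the $e_i$ add up to $32$. So $\sum_i\phi(e_i)$ is represented by idempotent matrices whose normalized rank tends to $1$, and therefore equals $1$.
\end{proof}

Call a subset of $M_n(A)$ \emph{tame} if it lies in $gM_n(\Zh)g^{-1}$ for some $g\in\GL_n(A)$. Since $\Zh$ is a principal ideal domain, every idempotent in a tame subring of $M_{32}(A)$ is split. Lemma~\ref{phi} thus gives
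\[
	\phi(e+e')=1-\phi(1-e-e')=\phi(e)+\phi(e')
\]
for every tame pair of orthogonal idempotents. Consequently $\phi$ is a homomorphism on the Boolean algebra generated by any finite tame set of commuting idempotents.

For a tame involution $r$, define the involution
\[
	\Phi(r):=1-2\phi\Big(\frac{1-r}2\Big).
\]
For a tame pair of commuting involutions, we then have
\begin{equation}
\label{comm}
	\Phi(rs)=\Phi(r)\Phi(s)=\Phi(s)\Phi(r).
\end{equation}

We regard $M_8(A)\subseteq M_{16}(A)\subseteq M_{32}(A)$ as subrings by tensoring with $2\times2$ identity matrices. The two spare tensor factors let us go beyond commuting pairs. The argument is a form of the magic square~\cite{mermin}, used much as in Slofstra's encoding of conjugacy relations~\cite{slofstra}.

\begin{lem}
\label{conj}
For every tame pair of involutions $r,s\in M_8(A)$, we have $\Phi(rsr)=\Phi(r)\Phi(s)\Phi(r)$.
\end{lem}

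\begin{proof}
Let $X=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $Z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

We first prove the identity for a tame pair of involutions $a,b\in M_{16}(A)$ such that $aba$ commutes with $b$. Then $c:=abab$ is an involution commuting with $a$ and $b$, and $ab=cba$. In $M_{32}(A)$, consider the involutions
\[
	u:=\frac{1+c}2\otimes1+\frac{1-c}2\otimes Z,\qquad v:=1\otimes X.
\]
They commute with $a$ and $b$, they satisfy $uv=cvu$, and the set $\{a,b,u,v\}$ is tame. Thus $au$ commutes with $bv$, and $av$ commutes with $bu$, while
\[
	(au)(bv)=c\,(av)(bu).
\]
Write $\hat a$ for $\Phi(a)$, and so on. By~\eqref{comm}, the last equation gives $\hat a\hat b\hat u\hat v=\hat c\,\hat a\hat b\hat v\hat u$, that is, $\hat u\hat v=\hat c\,\hat v\hat u$. The commutation of $au$ with $bv$ gives $\hat a\hat b\hat u\hat v=\hat b\hat a\hat v\hat u$. Together these imply $\hat a\hat b=\hat c\,\hat b\hat a$, and hence $\hat a\hat b\hat a=\Phi(cb)=\Phi(aba)$.

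Now let $r,s\in M_8(A)$ be as in the statement. The special case applies to $a=r\otimes X$ together with either of $b=\diag(s,1)$ and $b=\diag(1,s)$. Multiplying the two resulting identities gives $\Phi(a)\Phi(s)\Phi(a)=\Phi(rsr)$. Finally, $\Phi(a)=\Phi(r)\Phi(1\otimes X)$, and the involution $\Phi(1\otimes X)$ commutes with $\Phi(r)$ and $\Phi(s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{recover}]
All matrices over $A$ in this proof lie in $M_8(A)$, and tameness is always witnessed by a diagonal matrix. The idempotents $\epsilon_i:=\phi(E_{ii})$ are pairwise orthogonal with sum $1$. For $i\ne j$ and $u\in A^\times$, consider the involution
\[
	r_{ij}(u):=1-E_{ii}-E_{jj}+uE_{ij}+u^{-1}E_{ji}=r_{ji}(u^{-1}).
\]
By Lemma~\ref{conj} with $s=1-2E_{ii}$, conjugation by $\Phi(r_{ij}(u))$ exchanges $\epsilon_i$ and $\epsilon_j$. For $k\ne i,j$, the idempotent $(1-r_{ij}(u))/2$ is orthogonal to $E_{kk}$, so that $\Phi(r_{ij}(u))\epsilon_k=\epsilon_k$. Therefore
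\[
	\Phi(r_{ij}(u))=1-\epsilon_i-\epsilon_j+t_{ij}(u)+t_{ji}(u^{-1}),\qquad t_{ij}(u):=\epsilon_i\,\Phi(r_{ij}(u))\,\epsilon_j,
\]
and squaring gives $t_{ij}(u)t_{ji}(u^{-1})=\epsilon_i$. For distinct $i,j,k$, we have $r_{ij}(u)r_{jk}(v)r_{ij}(u)=r_{ik}(uv)$. So Lemma~\ref{conj} also yields
\begin{equation}
\label{steinberg}
	t_{ij}(u)\,t_{jk}(v)=t_{ik}(uv).
\end{equation}

In particular, the $\epsilon_i$ and the $t_{ij}(1)$ form a system of matrix units, which identifies $S$ with $M_8(S_0)$ for $S_0:=\epsilon_1S\epsilon_1$. Write $t_{ij}(u)=\pi_{ij}(u)E_{ij}$. Setting $v=1$ or $u=1$ in~\eqref{steinberg} shows that $\pi_{ij}$ depends on neither index. We thus obtain a group homomorphism $\pi:A^\times\to S_0^\times$ with
\begin{equation}
\label{transp}
	\Phi(r_{ij}(u))=r_{ij}(\pi(u)).
\end{equation}

We claim that for $u_1,\dots,u_8\in A^\times$,
\begin{equation}
\label{sums}
	\sum_iu_i=\sum_iu_i^{-1}=0\qquad\Longrightarrow\qquad\sum_i\pi(u_i)=0.
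\end{equation}
Identify the eight indices with $\F_2^3$, and let $Y_1,Y_2,Y_3$ be the permutation matrices of the translations by the standard basis vectors. Each of them is a product of four commuting involutions $r_{ij}(1)$. The idempotent $J:=\prod_k(1+Y_k)/2$ has all entries equal to $1/8$.

Put $g:=\diag(u_i)$ and $\tilde g:=\diag(\pi(u_i))$. Then~\eqref{comm} and~\eqref{transp} give $\Phi(gY_kg^{-1})=\tilde gY_k\tilde g^{-1}$. Hence $\phi(gJg^{-1})=\tilde gJ\tilde g^{-1}$, and likewise $\phi(J)=J$. The hypothesis of~\eqref{sums} says that $JgJ=Jg^{-1}J=0$, so $J$ and $gJg^{-1}$ are orthogonal. Their images are orthogonal too, so $J\tilde gJ=0$. This is the conclusion of~\eqref{sums}.

Applying~\eqref{sums} to four copies each of $1$ and $-1$ shows that $\pi(-1)=-1$. Since $f$ is palindromic, \eqref{sums} also applies to
\[
	(z^4,\,-z^3,\,-z^3,\,-z,\,-z,\,1,\,1,\,-1),
\]
and gives $f(\pi(z))=0$. So the homomorphism $\Gamma\to S_0^\times$ induced by $\pi$ extends to a ring homomorphism $A\to S_0$. Compose it with the diagonal embedding $S_0\to M_8(S_0)=S$.
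\end{proof}

\begin{ex}
\label{schlafli}
Let $\Sigma$ be the Schl\"afli graph. As observed by Haemers~\cite{haemers}, we have $\vartheta(\bar\Sigma)=9$, while there is an integer matrix of rank $7$ with unit diagonal which vanishes on the edges of $\Sigma$. This matrix factors through $\Z^7$, giving an integral solution of~\eqref{factor} with $d=7$ and $r=1$. Hence the join $\Sigma+K_{25}$ admits a homomorphism to $\cG$. The Lov\'asz number of its complement is $34$.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{recover} and Corollary~\ref{nohom}, some finite induced subgraph $G$ of $\cG$ has $\Ha_\C(G)>32$. Enlarge it so that it contains the clique of diagonal matrix units and the image of the homomorphism from Example~\ref{schlafli}. Then $\omega(G)\ge32$ and $\vartheta(\bar G)\ge34$. The equalities follow from Lemma~\ref{upper}, since $\Theta(\bar G)$ lies between $\omega(G)$ and every semiring-homomorphic invariant.
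\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
The limit exists because $\Ha_\F(G)\le|V(G)|$, and the defining conditions of a semiring-homomorphic invariant pass to pointwise limits.

The entries of a complex solution of~\eqref{factor} generate a finitely generated ring of characteristic zero. For all large $\ell$, this ring maps to a finite field of characteristic $\ell$. Restricting scalars to $\F_\ell$ preserves $d/r$. Hence $\eta\le\Ha_\C$, and the inequality is strict on the graph of Theorem~\ref{main}.
\end{proof}

\section{Graphs on which the Haemers bounds cannot be lowered}
\label{sec_perfect}

The next lemma bounds from below every invariant that lies under a Haemers bound. It turns a one-sided vanishing condition into a two-sided one by fixing the composition of words, a device familiar from the study of Sperner capacity~\cite{CFGLS}. Ratios like the one in its conclusion were considered in~\cite{ADRSW}.

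\begin{lem}
\label{triangular}
Let $G$ have $m$ linearly ordered vertices, and let $x_v\in\F^D$ be vectors such that
\begin{equation}
\label{span}
	x_v\notin\operatorname{span}\{\,x_u\mid u<v,\ u\not\sim v\,\}\qquad\text{for all } v\in V(G).
\end{equation}
Then $\eta(G)\ge m/D$ for every semiring-homomorphic $\eta\le\Ha_\F$. Moreover,
\[
	\sup_H\frac{\Theta(\overline{G\ast H})}{\Theta(\bar H)}\ge\frac mD,
\]
where $H$ ranges over nonempty finite graphs.
\end{lem}

\begin{proof}
Choose linear forms $y_v$ with $y_v(x_v)=1$ which vanish on the span in~\eqref{span}. Let $T\subseteq V(G)^n$ be a largest set of words which are rearrangements of each other, so that $|T|\ge m^n/(n+1)^m$. Let $H_n$ be the complement of the subgraph of $G^{\ast n}$ induced on $T$. The pairs $(w,w)$ with $w\in T$ form a clique in $G^{\ast n}\ast H_n$.

Suppose that $w\sim w'$ in $H_n$. The two words are distinct rearrangements of each other, so $w'_i<w_i$ for some $i$. Since $w'_i\not\sim w_i$, the form $\bigotimes_iy_{w_i}$ vanishes on $\bigotimes_ix_{w'_i}$. Thus~\eqref{factor} holds for $H_n$ with $d=D^n$ and $r=1$, and $\Theta(\bar H_n)\le\Ha_\F(H_n)\le D^n$.

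If $c$ denotes either $\eta(G)$ or the supremum in the statement, it follows that $|T|\le c^nD^n$. Let $n\to\infty$.
\end{proof}

\begin{ex}
\label{holes}
Let $m=2k+1\ge5$.

For $G=\bar C_m$, order the vertices $0,\dots,m-1$ along the cycle. With $a,b$ a basis of $\F^2$, assign to them the vectors
\[
	a,\ b,\ a+b,\ a,\ b,\ \dots,\ a,\ b.
\]
Consecutive vectors are independent, and both non-neighbours of the last vertex carry $a$. So~\eqref{span} holds with $D=2$.

For $G=C_m$, with vertices $0,\dots,2k$ along the cycle, let $b_1,\dots,b_k$ be a basis of $\F^k$. Put $x_{2j-1}=x_{2j}=b_j$ and $x_0=b_1+\dots+b_k$. List the vertices in the order
\[
	2k,\ 2k-2,\ \dots,\ 2,\ 0,\ 2k-1,\ 2k-3,\ \dots,\ 1.
\]
Then~\eqref{span} holds with $D=k$. In terms of the dual basis, it is witnessed by $b_j^*$ at the vertex $2j$ for $j\ge1$, by $b_k^*$ at $0$, by $b_j^*-b_{j-1}^*$ at $2j-1$ for $j\ge2$, and by $b_1^*$ at $1$.

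In both cases, $m/D$ is the fractional chromatic number of $G$, which is at least $\Ha_\F(G)$. So every semiring-homomorphic $\eta\le\Ha_\F$ agrees with $\Ha_\F$ on $G$.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{perfect}]
An induced subgraph $G$ of a perfect graph is homomorphically equivalent to a complete graph. All semiring-homomorphic invariants agree on it, and the identity follows from Zuiddam's formula.

By the strong perfect graph theorem~\cite{CRST}, an imperfect graph has an induced subgraph $G$ isomorphic to $\bar C_m$ or $C_m$ for some $m=2k+1\ge5$. Lov\'asz's bound~\cite{lovasz} gives
\[
	\Theta(C_m)\le\frac{m\cos(\pi/m)}{1+\cos(\pi/m)}<\frac m2,\qquad
	\Theta(\bar C_m)\le1+\frac1{\cos(\pi/m)}<\frac mk.
\]
So Lemma~\ref{triangular} and Example~\ref{holes} provide a graph $H$ with $\Theta(\overline{G\ast H})>\Theta(\bar G)\,\Theta(\bar H)$.
\end{proof}

\section{Some open problems}
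\label{sec_open}

Our results do not classify the semiring-homomorphic invariants, nor do they decide whether $\Theta$ is computable. On the graph of Theorem~\ref{main}, the capacity is also certified by finite-dimensional representations in odd characteristic. This suggests:

\begin{prob}
Is there a graph $G$ with $\Htr(G)<\inf_\F\Ha_\F(G)$, where $\F$ ranges over all fields?
\end{prob}

The proof of Theorem~\ref{rigid} depends on positive definite inner products, and we know of no substitute for them over finite fields.

\begin{prob}
Is $\Ha_{\F_\ell}$ a minimal semiring-homomorphic invariant? Does Theorem~\ref{sylvester} hold in positive characteristic?
\end{prob}

Corollary~\ref{limit} identifies what the Haemers bounds do not converge to as the characteristic grows.

\begin{prob}
Does $\lim_{\ell\to\infty}\Ha_{\F_\ell}(G)$ exist for every finite graph $G$?
\end{prob}

\end{document}
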